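\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathcal E}
\def\D{\mathcal D}
\def\Os{\mathcal O_\mu}
\def\e{\varepsilon}
\def\d{\,\mathrm d}
\def\pv{\mathrm{p.v.}}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Hypothesis}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{Example}{Example}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}
\allowdisplaybreaks

\title{\textbf{The Osgood threshold and singularity formation\\ in the De Gregorio equation on the circle}}
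\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical modulus of continuity for the periodic De Gregorio equation with mean-zero vorticity. We first show that every solution breaks down no later than the time $\int|\omega_0|^{-1}\d x$. We then consider data with exactly one zero at which the Hilbert transform is positive, a class containing all data with two zeros. If $|\omega_0|$ is comparable to an admissible modulus $\mu$ near that zero, and the other zeros are compressed, the solution is global if and only if $\int_0\d r/\mu(r)=\infty$. No symmetry or smallness is assumed. In particular, log-Lipschitz and $H^{3/2}$ data in the class are global, whereas any higher power of the logarithm produces blow-up, and this blow-up is of Type II. Finally, generic $H^{3/2}$ data generate unbounded solutions, and the ground state is unstable in $H^{3/2}$.
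\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the vorticity model
\begin{equation}\label{eq:DG}
\partial_t\omega+u\,\partial_x\omega=\omega\,\partial_xu,\qquad \partial_xu=H\omega,\qquad x\in\T=\R/2\pi\mathbb Z,
\end{equation}
where $\omega$ has mean zero and
\[
Hf(x)=\frac1{2\pi}\pv\int_\T f(y)\cot\frac{x-y}2\d y .
\]
De Gregorio \cite{DG} obtained \eqref{eq:DG} by restoring advection in the Constantin--Lax--Majda (CLM) model \cite{CLM} of vortex stretching in three-dimensional ideal flow.

\subsection{Motivation: the critical regularity of the vorticity}

Let $\phi$ be the flow of $u$. Equation \eqref{eq:DG} is equivalent to
\begin{equation}\label{eq:Cauchy}
\omega(t,\phi(t,x))=\phi_x(t,x)\,\omega_0(x),\qquad
\phi_x(t,x)=\exp\int_0^t u_x(t',\phi(t',x))\d t' .
\end{equation}
Thus the zeros of $\omega$ move with the flow. Suppose that $|\omega_0|\approx\mu(r)$ at distance $r$ from a zero, and that a neighbourhood of this zero has been stretched by a factor $K$. Material from distance $1/K$ then occupies the unit scale, with amplitude $K\mu(1/K)$. This suggests the law
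\begin{equation}\label{eq:heuristic}
\frac{\mathrm d}{\mathrm dt}\log K\approx K\mu(1/K),
\end{equation}
whose solutions explode exactly when $\int_0\d r/\mu(r)<\infty$. The argument is only heuristic. It ignores the distortion of the flow and the nonlocal influence of the rest of the vorticity, and both are of the same order as the terms retained. We are led to the following question.

\begin{quote}
\textbf{Threshold question:} \emph{Which modulus of continuity separates finite-time blow-up from global regularity in \eqref{eq:DG}, and what happens in the critical Sobolev space $H^{3/2}$?}
\end{quote}

Computations of Okamoto, Sakajo and Wunsch \cite{OSW} indicate that smooth periodic solutions are global. Lei, Liu and Ren \cite{LLR} proved global regularity for vorticity of one sign. Jia, Stewart and \v Sver\'ak \cite{JSS} proved that the ground states $A\sin(x-x_*)$ are asymptotically stable under $C^2$ perturbations. They singled out $H^{3/2}$ as the borderline space and anticipated more complicated dynamics there. On the line, Chen, Hou and Huang \cite{CHH} found blow-up from smooth data.

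For rough data, Elgindi and Jeong \cite{EJ} constructed $C^\alpha$ singularities on the line for small $\alpha$. They conjectured blow-up for every $\alpha<1$ and global regularity in $C^1$. Further examples with small $\alpha$ appear in \cite{CHH,CMZ}.

The closest work is that of Chen \cite{Chen}, who considered odd periodic data of one sign on a half-period. He proved global regularity in $H^1$ when $\omega_0/x$ is bounded and a weighted integral of $\omega_{0,x}^2/\omega_0$ is finite. For each $\alpha<1$ and $s<3/2$ he also constructed a datum in $C^\alpha\cap H^s$ that blows up. More recently, Hou, Qin and Song \cite{HQS} studied the equation with advection term $a\,u\omega_x$. They proved that a finite inverse-vorticity moment forces blow-up when $0<a<1$. They also obtained global regularity for $a\ge1/2$ in the odd, one-signed class, under a bound at the origin and a condition at interior zeros.

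To our knowledge, the position of the threshold between the H\"older classes and the Lipschitz class has not been determined, even for odd data. We show that it is given by the Osgood condition, as \eqref{eq:heuristic} predicts, and we do so without symmetry.

\subsection{The transported maximum and the reciprocal strain}

Our method comes from the study of the stochastic C\'ordoba--C\'ordoba--Fontelos (CCF) equation by Alonso-Or\'an, Granero-Belinch\'on, Miao and Tang \cite{AGMT}. Those authors follow a global maximum $z_0(t)$ of the transported scalar $v$ and monitor
\[
M(t)=\Lambda v(t,z_0(t)),\qquad \Lambda=(-\partial_x^2)^{1/2}.
\]
An identity of Silvestre and Vicol \cite{SV} gives a Riccati equation for $M$ with a nonnegative nonlocal energy $\E$. Blow-up follows because the positive quantity $1/M$ is forced to decrease at a fixed rate.

For \eqref{eq:DG} we write $\omega=v_x$, so that $u_x=\Lambda v$. A Riccati equation again holds, but the energy has the opposite sign:
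\begin{equation}\label{eq:Riccati-intro}
(\partial_t+u\partial_x)\zeta=\tfrac12\zeta^2-\E,\qquad \zeta=u_x-\mathrm i\omega,\qquad \E\ge0 .
\end{equation}
It therefore cannot force the strain to explode along a single trajectory. Nevertheless, both ingredients of \cite{AGMT} can be adapted.

First, we replace $1/M$ by a function $\Theta(\zeta)$, homogeneous of degree $-1$, such that $\phi_x\Theta(\zeta)$ decreases at rate at least $\phi_x$ along every trajectory on which it is finite. The integral of $\phi_x$ is the length of the circle. Hence $\int\Theta(\zeta)\d x$ is positive and decreases at rate at least $2\pi$. This gives blow-up.

Second, although $v$ is not transported, \eqref{eq:Riccati-intro} shows that its global maximum is transported whenever $\omega_0$ has only one zero $x_0$ with $H\omega_0(x_0)>0$. At that maximum we prove
\begin{equation}\label{eq:key-intro}
\int_0^tM^2\d t'\le C\int_\R\frac{v_0(x_0)-v_0(x_0+y)}{y^2\,(|y|+\e)}\d y,
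\qquad \e=\exp\Big(-5\int_0^tM\d t'\Big).
\end{equation}
This is an integrated form of the upper bound in \eqref{eq:heuristic}, and it gives global regularity.

\section{Notation, background and main results}

\subsection{Function spaces and related notation}

Functions on $\T$ are identified with periodic functions on $\R$. We write $X^s$ for the real-valued functions in $H^s(\T)$ with mean zero. The operator $H$ has symbol $-\mathrm i\sgn k$, which is opposite to the convention in \cite{AGMT}, and $\Lambda=H\partial_x$. On the line we use
\[
H_\R f(y)=\frac1\pi\pv\int_\R\frac{f(y')}{y-y'}\d y',\qquad \Lambda_\R=H_\R\partial_y .
\]
For $\omega\in X^1$, let $v$ be its mean-zero primitive, and set $u=Hv$ and $\zeta=H\omega-\mathrm i\omega$. At a critical point $x$ of $v$,
\begin{equation}\label{eq:Lambda}
H\omega(x)=\Lambda v(x)=\frac1\pi\int_\R\frac{v(x)-v(x+y)}{y^2}\d y .
\end{equation}
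The integral converges absolutely, since $v\in C^{1,1/2}$.

Throughout, $\omega_0\in X^1\setminus\{0\}$, and $\omega$ is the maximal $H^1$ solution, with lifespan $T^*$; see Lemma~\ref{lem:local}. We put
\[
\Gamma(t)=\int_0^t\max_\T u_x(t',\cdot)\d t' .
\]
The positive constants $c,C$ may depend on $\omega_0$ and on the modulus $\mu$ below, unless they are called absolute. They never depend on time.

\subsection{Structure of the initial data}

\begin{Definition}
A zero $x$ of $\omega\in X^1$ is \emph{active} if $H\omega(x)>0$, and \emph{compressed} if $H\omega(x)<0$.
\end{Definition}

By \eqref{eq:Lambda}, a global maximum of $v$ is an active zero and a global minimum is a compressed zero. The active zeros of $\omega_0$ are the points at which the explicit CLM solution formula becomes singular \cite{CLM}.

\begin{Definition}
A function $\mu:(0,1]\to(0,\infty)$ is an \emph{admissible modulus} if $\mu(r)/r$ is nonincreasing and $\mu(r)/\sqrt r$ is nondecreasing. We then set
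\[
\sigma(s)=\mathrm e^s\mu(\mathrm e^{-s}),\qquad
\Os(\lambda)=\int_{\mathrm e^{-\lambda}}^1\frac{\mathrm dr}{\mu(r)}=\int_0^\lambda\frac{\mathrm ds}{\sigma(s)} .
\]
We call $\mu$ \emph{Osgood} if $\Os(\infty)=\infty$.
\end{Definition}

The function $\sigma$ is nondecreasing.

\begin{Example}
The powers $r^\alpha$ with $\frac12\le\alpha\le1$ are admissible. So are
\[
\mu_q(r)=r\Big(2q+1+\log\frac1r\Big)^q,\qquad q\ge0 .
\]
The modulus $\mu_q$ is Osgood if and only if $q\le1$.
\end{Example}

\subsection{Statement of the main results}

For $z\in\mathbb C$, with $|\arg z|\le\pi$, define
\[
\Theta(z)=
\begin{cases}
2(\pi-|\arg z|)/|\Im z|,& z\notin\R,\\
2/|z|,& z\in(-\infty,0),\\
\infty,& z\in[0,\infty).
\end{cases}
\]
Since $\theta\le\tan\theta$ on $[0,\pi/2)$, we have
\begin{equation}\label{eq:Theta-bounds}
\Theta(z)\le\frac{2\pi}{|\Im z|},\qquad\text{and}\qquad \Theta(z)\le\frac2{|\Re z|}\quad\text{if }\Re z<0 .
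\end{equation}
The first theorem places no restriction on the sign pattern of the data.

\begin{Theorem}[Finite-time breakdown]\label{thm:blowup}
Let $\omega_0\in X^1\setminus\{0\}$.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=0.8cm]
\item The lifespan satisfies
\[
T^*\le\frac1{2\pi}\int_\T\Theta\big(H\omega_0-\mathrm i\omega_0\big)\d x\le\int_\T\frac{\mathrm dx}{|\omega_0(x)|}.
\]
\item Let $\mu$ be admissible. Suppose that $\omega_0$ has finitely many zeros, and that $|\omega_0(x_j+y)|\ge c\mu(|y|)$ for small $y\ne0$ at every zero $x_j$ that is not compressed. Then
\begin{equation}\label{eq:lower-clock}
t\le C\big(1+\Os(\Gamma(t))\big),\qquad 0\le t<T^* .
\end{equation}
In particular, $T^*<\infty$ if $\mu$ is not Osgood.
\end{enumerate}
\end{Theorem}

For the converse we use the following hypothesis.

\begin{Hypothesis}\label{hyp}
The datum $\omega_0\in X^1$ has exactly one active zero $x_0$.
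\end{Hypothesis}

This holds whenever $\omega_0$ has exactly two zeros. It also allows any number of further zeros with $H\omega_0\le0$. Under Assumption~\ref{hyp} we write
\[
z_0(t)=\phi(t,x_0),\qquad M(t)=\Lambda v(t,z_0(t)),\qquad \tau(t)=\int_0^tM(t')\d t' .
\]

\begin{Theorem}[Global regularity under the Osgood condition]\label{thm:global}
Let Assumption~\ref{hyp} hold. Suppose that $|\omega_0(x_0+y)|\le C\mu(|y|)$ for $0<|y|\le1$, with $\mu$ admissible. Then
\begin{equation}\label{eq:upper-clock}
\Os(\tau(t))\le C(1+t),\qquad 0\le t<T^* .
\end{equation}
If $\mu$ is Osgood, then $T^*=\infty$. If $T^*<\infty$, then $\tau(t)\to\infty$ as $t\uparrow T^*$, and
\begin{equation}\label{eq:terminal}
T^*-t\ge c\int_{10\tau(t)}^\infty\frac{\mathrm ds}{\sigma(s)}\qquad\text{whenever }\tau(t)\ge1 .
\end{equation}
\end{Theorem}

The two theorems combine to give the threshold.

\begin{Theorem}[Sharp threshold and rates]\label{thm:threshold}
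Let $\mu$ be admissible.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=0.8cm]
\item All data that satisfy Assumption~\ref{hyp} and have a multiple of $\mu$ as modulus of continuity generate global solutions if and only if $\mu$ is Osgood.
\item Let Assumption~\ref{hyp} hold. Suppose that the other zeros are finitely many and compressed, and that $c\mu(|y|)\le|\omega_0(x_0+y)|\le C\mu(|y|)$ for small $y\neq0$. Then
\[
T^*=\infty\quad\Longleftrightarrow\quad\int_0^1\frac{\mathrm dr}{\mu(r)}=\infty .
\]
\item Take $\mu=\mu_q$ in {\rm(ii)}. If $q\le1$, then for large $t$,
\begin{align*}
\tau(t)&\le Ct^{1/(1-q)},&\Gamma(t)&\ge c\,t^{1/(1-q)}&&(0\le q<1),\\
\tau(t)&\le \mathrm e^{Ct},&\Gamma(t)&\ge \mathrm e^{ct}&&(q=1).
\end{align*}
If $q>1$, then $T^*<\infty$ and
\[
\limsup_{t\uparrow T^*}\,(T^*-t)^{q/(q-1)}M(t)>0 .
\]
In particular, the blow-up is of Type II: $(T^*-t)\|H\omega(t)\|_{L^\infty}$ is unbounded.
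\end{enumerate}
\end{Theorem}

Our last result concerns the Sobolev scale. Set
\[
\ell_q(x)=\Big(\log\frac{\mathrm e}{|\sin(x/2)|}\Big)^q .
\]

\begin{Theorem}[The endpoint $H^{3/2}$]\label{thm:endpoint}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)},leftmargin=0.8cm]
\item Every $\omega_0\in X^{3/2}$ satisfying Assumption~\ref{hyp} has $T^*=\infty$.
\item For $1\le s\le\frac32$, the data with $\sup_{t<T^*}\|H\omega(t)\|_{L^\infty}=\infty$ form a dense $G_\delta$ subset of $X^s$. For $1\le s<\frac32$, the data with $T^*<\infty$ are dense in $X^s$.
\item Let $\omega_0=-(1+\delta\ell_q)\sin x$, with $\delta>0$ arbitrary. If $0<q<\frac12$, then $\omega_0\in X^{3/2}$, $T^*=\infty$, and
\[
\limsup_{t\to\infty}t^{-q/(1-q)}\|H\omega(t)\|_{L^\infty}>0 .
\]
If $q>1$, then $\omega_0\in X^s$ for every $s<\frac32$, and $T^*<\infty$.
\end{enumerate}
\end{Theorem}

\begin{Remark}[Scope and relation to earlier work]\label{rem:scope}
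\leavevmode
\begin{enumerate}[label={\bf(\arabic*)},leftmargin=0.8cm]
\item \textbf{Blow-up.}
The singular solutions of \cite{Chen} arise from specially constructed odd data. Theorem~\ref{thm:blowup} applies to every $H^1$ datum whose zeros are H\"older cusps, and to data that miss the Lipschitz class by a power of a logarithm. Part (i) is an inverse-moment criterion of the kind found in \cite{HQS} for weaker advection.

\item \textbf{Regularity.}
Weighted moments of $\omega$ at a stagnation point, and the positivity of the associated quadratic forms, go back to \cite{CCF}. For \eqref{eq:DG} they were developed in \cite{CHH,Chen}, in the odd class. Here the sign of $v(z_0)-v$ replaces oddness. We also keep the dissipative term, which yields the square of $M$ in \eqref{eq:key-intro}. This is what allows us to reach the exact Osgood condition.

\item \textbf{The ground state.}
Part (iii) of Theorem~\ref{thm:endpoint} shows that the $C^2$ stability theorem of \cite{JSS} fails in $H^{3/2}$. By part (ii), convergence to equilibrium in any $H^s$ with $s>\frac12$ fails for generic $H^{3/2}$ data.

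\item \textbf{What is not proved.}
The global existence statements require Assumption~\ref{hyp}. With several active zeros, the maximum of $v$ may jump from one trajectory to another, and our estimate does not cover this. We make no claim of global regularity for such data. Theorem~\ref{thm:blowup} and Theorem~\ref{thm:endpoint}(ii) are free of this restriction.
\end{enumerate}
\end{Remark}

\subsection{Plan of the paper}

Section~\ref{sec:prelim} contains the local theory, the Riccati equation and a coercivity estimate on the half-line. In Section~\ref{sec:blowup} we introduce the reciprocal strain and prove Theorem~\ref{thm:blowup}. In Section~\ref{sec:global} we follow the maximum of $v$, establish \eqref{eq:key-intro}, and prove Theorem~\ref{thm:global}. Theorems~\ref{thm:threshold} and~\ref{thm:endpoint} are deduced in Section~\ref{sec:threshold}.

\section{Preliminaries}\label{sec:prelim}

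We use the following local theory.

\begin{Lemma}[{\cite[Section~3]{OSW}}]\label{lem:local}
For each $\omega_0\in X^1$, equation \eqref{eq:DG} has a unique maximal solution
\[
\omega\in C([0,T^*);X^1)\cap C^1([0,T^*);L^2).
\]
If $T^*<\infty$, then $\|\omega(t)\|_{H^1}$ is unbounded on $[0,T^*)$.
\end{Lemma}

Since $u\in C([0,T^*);C^1)$, the flow $\phi$ consists of $C^1$ diffeomorphisms and \eqref{eq:Cauchy} holds. The derivative $\eta=\omega_x$ solves $\eta_t+u\eta_x=\omega H\eta$. The $L^2$ estimate for this transport equation, justified by Friedrichs mollification, gives
\begin{equation}\label{eq:H1}
\|\omega_x(t)\|_{L^2}^2\le\|\omega_{0,x}\|_{L^2}^2\exp\int_0^t\Big(\max_\T u_x+2\|\omega\|_{L^\infty}\Big)\d t' .
\end{equation}

The next lemma is a periodic form of the identity in \cite[Section~3]{SV}. Bauer, Kolev and Preston \cite{BKP} use a related inequality to derive an Ermakov--Pinney equation for the Wunsch model. We give the short proof.

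\begin{Lemma}[Riccati equation]\label{lem:Riccati}
There is a continuous function $\E\ge0$ on $[0,T^*)\times\T$ with the following property. For every $x\in\T$, the functions $S=u_x(t,\phi(t,x))$ and $\Omega=\omega(t,\phi(t,x))$ are $C^1$ in $t$, and
\begin{equation}\label{eq:Riccati}
\dot S=\tfrac12S^2-\tfrac12\Omega^2-\E(t,\phi(t,x)),\qquad \dot\Omega=S\Omega .
\end{equation}
\end{Lemma}

\begin{proof}
Write $v=\Re\sum_{j\ge1}c_j\mathrm e^{\mathrm ijx}$. Then $u=\Im\sum_{j\ge1}c_j\mathrm e^{\mathrm ijx}$ and $\zeta=\sum_{j\ge1}jc_j\mathrm e^{\mathrm ijx}$. Define
\[
\E=\frac12\sum_{n\ge1}(2n-1)\Big|\sum_{j\ge n}c_j\mathrm e^{\mathrm ijx}\Big|^2
=\frac12\sum_{j,l\ge1}\min(j,l)^2c_j\overline{c_l}\,\mathrm e^{\mathrm i(j-l)x}.
\]
Since $\sum_{j\ge n}|c_j|\le Cn^{-3/2}\|\omega\|_{H^1}$, the map $\omega\mapsto\E$ is continuous from $X^1$ to $C(\T)$.

We claim that $uH\omega_x-H(u\omega_x)=-\E$. By density, we may assume that $\omega$ is a trigonometric polynomial. Pairs of frequencies with the same sign contribute nothing. The term $\frac1{2\mathrm i}c_j\mathrm e^{\mathrm ijx}$ of $u$ and the term $-\frac12l^2\overline{c_l}\mathrm e^{-\mathrm ilx}$ of $\omega_x$ contribute
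\[
-\tfrac14l^2\big(1+\sgn(j-l)\big)c_j\overline{c_l}\,\mathrm e^{\mathrm i(j-l)x}.
\]
Adding the complex conjugate terms and exchanging $j$ and $l$ in them proves the claim.

The function $\zeta^2$ has only positive frequencies, so $H(u_x\omega)=\frac12(u_x^2-\omega^2)$. Applying $H$ to \eqref{eq:DG} therefore gives
\[
(\partial_t+u\partial_x)u_x=\tfrac12(u_x^2-\omega^2)-\E .
\]
Because $u_x\in H^1_{\rm loc}$ in $(t,x)$, the integrated form of this equation holds along almost every trajectory. By continuity it holds along all of them. The equation for $\Omega$ follows from \eqref{eq:Cauchy}.
\end{proof}

In particular $\dot S\le\frac12S^2$. By comparison, if $t\ge t_1$ and $S(t_1)\le P$, then
\begin{equation}\label{eq:comparison}
S(t)\le\frac{P}{1-\frac12P(t-t_1)}\qquad\text{as long as }P(t-t_1)<2 .
\end{equation}
Thus each of the conditions $S\le0$ and $S<0$ persists in time.

The following estimate supplies the dissipation. Its proof is a ground-state representation, as for the fractional Hardy inequality on a half-space \cite{BD}.

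\begin{Lemma}\label{lem:coercive}
Let $w\in H^1(\T)$ satisfy $w\ge0$ and $w(0)=0$, and let $0<\e\le1$. Define $h\in H^1(\R)$ by $h(\xi)=w(\xi-\e)/\xi$ for $\xi\ge\e$, and $h(\xi)=0$ otherwise. Then, with an absolute constant $c_0>0$,
\[
\D:=\int_0^\infty\frac h\xi\,\Lambda_\R h\d\xi\ge c_0\Big(\int_0^\infty\frac{w(y)}{(y+\e)^2}\d y\Big)^2 .
\]
\end{Lemma}

\begin{proof}
Put $k=h/\xi\in H^1(\R)$ and $\psi=h/\sqrt\xi$. Since $h$ and $k$ vanish on $(-\infty,\e]$,
\[
\D=\frac1{2\pi}\int_0^\infty\!\!\int_0^\infty\frac{(h(\xi)-h(\xi'))(k(\xi)-k(\xi'))}{(\xi-\xi')^2}\d\xi'\d\xi+\frac1\pi\int_0^\infty\frac{\psi^2}{\xi}\d\xi .
\]
With $m=(\xi+\xi')/(2\sqrt{\xi\xi'})$, the numerator equals
\[
m\,\big(\psi(\xi)-\psi(\xi')\big)^2-(m-1)\big(\psi(\xi)^2+\psi(\xi')^2\big).
\]
Moreover,
\[
\int_0^\infty\frac{m-1}{(\xi-\xi')^2}\d\xi'=\int_0^\infty\frac{\mathrm d\xi'}{2\sqrt{\xi\xi'}\,(\sqrt\xi+\sqrt{\xi'})^2}=\frac1\xi .
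\]
The terms containing $\int\psi^2/\xi$ are finite and cancel. Hence
\begin{equation}\label{eq:groundstate}
\D=\frac1{4\pi}\int_0^\infty\!\!\int_0^\infty\frac{\xi+\xi'}{\sqrt{\xi\xi'}}\,\frac{(\psi(\xi)-\psi(\xi'))^2}{(\xi-\xi')^2}\d\xi'\d\xi .
\end{equation}

Let $J=\int_0^\infty\psi\,\xi^{-1/2}\d\xi$, which is the integral in the statement, and let $J_8$ be the same integral over $(0,8)$. As $\e+2\pi<8$, we have $\int_\T w\le64J_8$. Periodicity then gives $J\le CJ_8$, with $C$ absolute.

Let $\bar\psi$ be the average of $\psi$ over $A=(100,100+2\pi)$. Then $\bar\psi\le 64J_8/(2000\pi)$, so $\bar\psi\int_0^8\xi^{-1/2}\d\xi\le\frac12J_8$. Consequently,
\[
\frac12J_8\le\int_0^8(\psi-\bar\psi)\,\xi^{-1/2}\d\xi\le\frac1{2\pi}\int_0^8\!\!\int_A|\psi(\xi)-\psi(\xi')|\,\xi^{-1/2}\d\xi'\d\xi .
\]
On $(0,8)\times A$, the kernel in \eqref{eq:groundstate} is bounded below by an absolute multiple of $\xi^{-1/2}$. The Cauchy--Schwarz inequality now gives $J_8^2\le C\D$.
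\end{proof}

\begin{Lemma}\label{lem:logs}
The function $\ell_q\sin x$ belongs to $X^s$ for all $q>0$ and $s<\frac32$. It belongs to $X^{3/2}$ if $0<q<\frac12$.
\end{Lemma}

\begin{proof}
The function is odd, and its derivative is $\ell_q\cos x-q\,\ell_{q-1}\cos^2(x/2)$. For any real $\beta$, the function $\ell_\beta$ is the trace of
\[
L_\beta(Z)=\Big(\log\frac{2\mathrm e}{|1-Z|}\Big)^\beta,\qquad |Z|<1,
\]
and $|\nabla L_\beta|=|\beta|L_{\beta-1}/|1-Z|$. Thus $L_\beta\in W^{1,r}$ for every $r<2$, and $L_\beta\in W^{1,2}$ if $\beta<\frac12$. The trace and Sobolev embedding theorems give $\ell_\beta\in H^\theta$ for every $\theta<\frac12$, and $\ell_\beta\in H^{1/2}$ if $\beta<\frac12$.
\end{proof}

\section{Finite-time breakdown: proof of Theorem~\ref{thm:blowup}}\label{sec:blowup}

\subsection{The reciprocal strain}

Write $\zeta_0=H\omega_0-\mathrm i\omega_0$.

\begin{Lemma}\label{lem:reciprocal}
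For every $x\in\T$ and $t<T^*$,
\[
\int_0^t\phi_x(t',x)\d t'\le\Theta(\zeta_0(x)).
\]
\end{Lemma}

\begin{proof}
We may assume that $\zeta_0(x)\notin[0,\infty)$. Set
\[
Y(t)=\phi_x(t,x)\,\Theta\big(\zeta(t,\phi(t,x))\big).
\]

Suppose first that $\omega_0(x)\ne0$. Then $\Omega$ does not vanish, and \eqref{eq:Riccati} shows that $Z=S+\mathrm i|\Omega|$ solves $\dot Z=\frac12Z^2-\E$. Its argument $\vartheta\in(0,\pi)$ satisfies
\[
\dot\vartheta=\Im\frac{\dot Z}Z=|\Omega|\Big(\frac12+\frac{\E}{|Z|^2}\Big).
\]
By \eqref{eq:Cauchy}, $|\Omega|=\phi_x|\omega_0(x)|$, and so $Y=2(\pi-\vartheta)/|\omega_0(x)|$. Therefore
\begin{equation}\label{eq:Y}
\dot Y=-\phi_x\Big(1+\frac{2\E}{S^2+\Omega^2}\Big).
\end{equation}

Suppose next that $\omega_0(x)=0$ and $S(0)<0$. Then $\Omega=0$, and $S<0$ by \eqref{eq:comparison}. Hence $Y=-2\phi_x/S$. Differentiating, and using $\partial_t\phi_x=S\phi_x$ and \eqref{eq:Riccati}, we again obtain \eqref{eq:Y}.

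In both cases $Y>0$ and $\dot Y\le-\phi_x$. Integration in time proves the lemma.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:blowup}}

We have $\int_\T\phi_x\d x=2\pi$. Also $\phi_x(t',x)\le\mathrm e^{\Gamma(t)}$ for $t'\le t$, because $\max u_x\ge0$. Lemma~\ref{lem:reciprocal} thus gives, for every measurable $E\subset\T$,
\begin{equation}\label{eq:length}
2\pi t\le\int_{\T\setminus E}\Theta(\zeta_0)\d x+|E|\,t\,\mathrm e^{\Gamma(t)},\qquad t<T^* .
\end{equation}
Taking $E=\varnothing$ and using \eqref{eq:Theta-bounds} proves (i).

For (ii), let $N$ be the number of zeros. Let $E$ be the union of the intervals of radius $r=\mathrm e^{-\Gamma(t)}/N$ around them. The last term in \eqref{eq:length} is then at most $2t$. By \eqref{eq:Theta-bounds}, $\Theta(\zeta_0)$ is bounded away from the zeros and near the compressed zeros. Near any other zero $x_j$, it is at most $C/\mu(|x-x_j|)$. Hence
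\[
(2\pi-2)t\le C+C\,\Os\big(\Gamma(t)+\log N\big)\le C+C\,\Os(\Gamma(t)),
\]
where the last step uses $\sigma\ge\mu(1)$. This is \eqref{eq:lower-clock}. If $\mu$ is not Osgood, its right-hand side is bounded, so $T^*<\infty$. \qed

\section{Global regularity: proof of Theorem~\ref{thm:global}}\label{sec:global}

\subsection{A blow-up criterion and persistence of the maximum}

We first show that breakdown is always detected at a zero. This does not require Assumption~\ref{hyp}.

\begin{Lemma}\label{lem:criterion}
Suppose that $T^*<\infty$. For each $t_1<T^*$, there is a zero of $\omega(t_1,\cdot)$ at which $u_x\ge2/(T^*-t_1)$.
\end{Lemma}

\begin{proof}
Suppose not. By compactness, there is $P$ with $0<P<2/(T^*-t_1)$ such that $\omega(t_1,\cdot)$ has no zero in the compact set $F=\{u_x(t_1,\cdot)\ge P\}$.

Along trajectories that lie outside $F$ at time $t_1$, estimate \eqref{eq:comparison} bounds $S$ from above, uniformly on $[t_1,T^*)$. The equation $\dot\Omega=S\Omega$ then bounds $|\Omega|$.

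Along trajectories that lie in $F$ at time $t_1$, consider $\kappa=(S^2+\Omega^2)/|\Omega|$. By \eqref{eq:Riccati},
\[
\dot\kappa=-2S\E/|\Omega| .
\]
As long as $S\ge0$, we therefore have $(S^2+\Omega^2)^{1/2}\le\kappa(t)\le\kappa(t_1)$. Once $S\le0$, it stays nonpositive and $|\Omega|$ does not increase. Thus $S\le\kappa(t_1)$ and $|\Omega|\le\kappa(t_1)$ on $[t_1,T^*)$. Moreover, $\kappa(t_1)$ is bounded on $F$.

Hence $\max u_x+2\|\omega\|_{L^\infty}$ is bounded on $[0,T^*)$. In view of \eqref{eq:H1}, this contradicts Lemma~\ref{lem:local}.
\end{proof}

Assumption~\ref{hyp} is in force for the rest of this section.

\begin{Lemma}\label{lem:max}
For every $t<T^*$, the point $z_0(t)$ is the only active zero of $\omega(t,\cdot)$, and it is the global maximum point of $v(t,\cdot)$. In particular, $M(t)>0$. If $T^*<\infty$, then $\tau(t)\to\infty$ as $t\uparrow T^*$.
\end{Lemma}

\begin{proof}
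By \eqref{eq:Cauchy}, the zeros of $\omega(t,\cdot)$ are the images of those of $\omega_0$. By \eqref{eq:comparison}, a zero that is not active initially never becomes active. So $z_0(t)$ is the only possible active zero. On the other hand, $v(t,\cdot)$ is not constant, and \eqref{eq:Lambda} shows that each of its global maxima is an active zero. This proves the first assertions. If $T^*<\infty$, Lemma~\ref{lem:criterion} gives $M(t)\ge2/(T^*-t)$, which is not integrable.
\end{proof}

\subsection{Evolution of a nonlocal moment at the maximum}

We pass to the frame of $z_0(t)$. For $y\in\R$, set
\[
w=v(t,z_0)-v(t,z_0+y),\qquad f=w_y=-\omega(t,z_0+y),\qquad U=u(t,z_0+y)-u(t,z_0).
\]
These functions are periodic in $y$. By Lemma~\ref{lem:max}, $w\ge0$ and $w(t,0)=f(t,0)=0$. We make no assumption on the sign of $f$. Equation \eqref{eq:DG} becomes
\begin{equation}\label{eq:f}
f_t=2U_yf-(Uf)_y .
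\end{equation}
By \eqref{eq:Lambda}, $M=M_++M_-$, where
\[
M_\pm=\frac1\pi\int_0^\infty\frac{w(t,\pm y)}{y^2}\d y\ge0 .
\]

We also have
\begin{equation}\label{eq:U}
U(y)=-y\,H_\R\Big[\frac wy\Big](y)=\frac y\pi\,\pv\int_\R\frac{w(y')}{y'(y'-y)}\d y' .
\end{equation}
Indeed, $w/y$ is an $L^2(\R)$-convergent series in the functions
\[
\frac{\mathrm e^{\mathrm iky}-1}y=\mathrm i\int_0^k\mathrm e^{\mathrm i\rho y}\d\rho,\qquad k\in\mathbb Z\setminus\{0\},
\]
on which $H_\R$ acts as multiplication by $-\mathrm i\sgn k$. Hence $H_\R[w/y]=(Hw(y)-Hw(0))/y=-U/y$.

For $\e>0$, define
\begin{equation}\label{eq:Q}
Q(t,\e)=\int_0^\infty\frac{f(t,y)}{(y+\e)^2}\d y=2\int_0^\infty\frac{w(t,y)}{(y+\e)^3}\d y\ge0 .
\end{equation}
By Lemma~\ref{lem:local}, $Q$ is a $C^1$ function of $(t,\e)$.

\begin{Lemma}\label{lem:dQ}
For $0<\e\le1$ and $t<T^*$,
\[
\partial_tQ(t,\e)\le-2c_0\Big(\int_0^\infty\frac w{(y+\e)^2}\d y\Big)^2+8M\int_0^\infty\frac{\e\,w}{y\,(y+\e)^3}\d y .
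\]
\end{Lemma}

\begin{proof}
Write $\xi=y+\e$. Using \eqref{eq:f} and $U(0)=0$, we integrate by parts to find
\begin{equation}\label{eq:dQ}
\partial_tQ=2\int_0^\infty\frac f{\xi^2}\Big(U_y-\frac U\xi\Big)\d y=2\int_0^\infty\frac f\xi\,\partial_y\Big(\frac U\xi\Big)\d y .
\end{equation}
Split $U=U^++U^-$, according to whether $y'>0$ or $y'<0$ in \eqref{eq:U}.

\smallskip
\emph{The contribution of $U^+$.}
Let $h$ and $\D$ be as in Lemma~\ref{lem:coercive}. The identity
\[
\frac y{y'(y'-y)}=\frac\xi{(y'+\e)(y'-y)}-\frac\e{y'(y'+\e)}
\]
gives
\[
\frac{U^+(y)}\xi=-H_\R h(\xi)-\frac b\xi,\qquad b=\frac\e\pi\int_0^\infty\frac{w(y')}{y'(y'+\e)}\d y'\in[0,\e M_+].
\]
We have $f/\xi=h'+h/\xi$, and $\int_\R h'\Lambda_\R h=\int_\R h'H_\R h'=0$. The contribution of $U^+$ to \eqref{eq:dQ} is therefore
\begin{equation}\label{eq:plus}
-2\D+2b\int_0^\infty\frac f{\xi^3}\d y=-2\D+6b\int_0^\infty\frac w{\xi^4}\d y\le-2\D+6M_+\int_0^\infty\frac{\e\,w}{y\,\xi^3}\d y .
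\end{equation}

\emph{The contribution of $U^-$.}
For $y>0$,
\[
U^-(y)=\frac1\pi\int_0^\infty w(-s)V_s(y)\d s,\qquad V_s(y)=\frac1s-\frac1{s+y}.
\]
Put $B=\xi^{-1}\partial_y(U^-/\xi)$. Since $0\le U^-_y\le M_-$, the function $B$ is bounded and tends to zero at infinity. The contribution of $U^-$ is thus
\[
2\int_0^\infty fB\d y=-2\int_0^\infty wB_y\d y,\qquad\text{where}\quad \xi^4B_y=3U^--3\xi U^-_y+\xi^2U^-_{yy}.
\]
Let $d=s+y$. A direct computation gives
\[
3V_s-3\xi V_s'+\xi^2V_s''=\Big(\frac{3y^2}{sd^2}-\frac{2y^2}{d^3}\Big)-\frac{3\e}{d^2}-\frac{4y\e+2\e^2}{d^3}.
\]
The bracket is nonnegative. Since $d\ge s$ and $d^3\ge4ys^2$, the whole expression is at least
\[
-\frac1{s^2}\Big(4\e+\frac{\e^2}{2y}\Big)\ge-\frac{4\e\,\xi}{s^2y}.
\]
We integrate this against $w(-s)/\pi\ge0$ and obtain $B_y\ge-4M_-\e/(y\xi^3)$. As $w(y)\ge0$, it follows that
\begin{equation}\label{eq:minus}
2\int_0^\infty fB\d y\le8M_-\int_0^\infty\frac{\e\,w}{y\,\xi^3}\d y .
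\end{equation}
Adding \eqref{eq:plus} and \eqref{eq:minus}, and applying Lemma~\ref{lem:coercive}, completes the proof.
\end{proof}

\subsection{The integrated strain estimate}

The positive term in Lemma~\ref{lem:dQ} can be absorbed by letting $\e$ grow with the strain and averaging over smaller values of $\e$.

\begin{Lemma}\label{lem:key}
There is an absolute constant $C$ such that, for every $t_1<T^*$,
\[
\int_0^{t_1}M(t)^2\d t\le C\int_\R\frac{w(0,y)}{y^2\,(|y|+\e_0)}\d y,\qquad \e_0=\mathrm e^{-5\tau(t_1)} .
\]
\end{Lemma}

\begin{proof}
For $0\le t\le t_1$, let $\e(t)=\e_0\mathrm e^{5\tau(t)}$. Then $\e\le1$ and $\dot\e=5M\e$. Set
\[
J(t)=\int_0^\infty\frac w{(y+\e)^2}\d y,\qquad I(t)=\int_0^\infty\frac{\e^2w}{y^2(y+\e)^2}\d y .
\]
Since $(y+\e)^2\le2y^2+2\e^2$, we have
\begin{equation}\label{eq:IJ}
I\le\pi M_+\le2(I+J).
\end{equation}

Fix $\lambda\in(0,1]$. Lemma~\ref{lem:dQ} and \eqref{eq:Q} give
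\begin{equation}\label{eq:lambda}
\frac{\mathrm d}{\mathrm dt}Q(t,\lambda\e)+2c_0J^2+30M\int_0^\infty\frac{\lambda\e\,w}{(y+\lambda\e)^4}\d y
\le8M\int_0^\infty\frac{\lambda\e\,w}{y\,(y+\lambda\e)^3}\d y .
\end{equation}
We shall use the elementary integrals
\begin{align*}
\int_0^1\frac{\lambda\e\d\lambda}{y\,(y+\lambda\e)^3}&=\frac\e{2y^2(y+\e)^2},\\
\int_0^1\frac{\lambda\e\d\lambda}{(y+\lambda\e)^4}&=\frac{\e\,(3y+\e)}{6y^2(y+\e)^3}\ge\frac\e{6y^2(y+\e)^2},\\
\int_0^1\frac{2\d\lambda}{(y+\lambda\e)^3}&=\frac{2y+\e}{y^2(y+\e)^2}\le\frac2{y^2(y+\e)} .
\end{align*}
Integrate \eqref{eq:lambda} over $t\in[0,t_1]$ and discard $Q(t_1,\lambda)\ge0$. Then integrate over $\lambda$, using Tonelli's theorem. The last term on the left gives at least $5\int MI/\e\d t$. The right-hand side gives $4\int MI/\e\d t$, which is finite by \eqref{eq:IJ}. Hence
\[
\int_0^{t_1}\Big(2c_0J^2+\frac{MI}\e\Big)\d t\le2\int_0^\infty\frac{w(0,y)}{y^2(y+\e_0)}\d y .
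\]
By \eqref{eq:IJ} and $\e\le1$, we have $MI/\e\ge I^2/\pi$. The integrand on the left is therefore at least an absolute multiple of $M_+^2$.

The reflection $\omega(t,x)\mapsto-\omega(t,-x)$ preserves \eqref{eq:DG}, Assumption~\ref{hyp} and $M$. It replaces $w(t,y)$ by $w(t,-y)$, and so it gives the corresponding bound for $M_-$. Adding the two bounds proves the lemma.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:global}}

By hypothesis, $w(0,y)\le C|y|\mu(|y|)$ for $|y|\le1$, and $w(0,\cdot)$ is bounded. For $0<\e\le1$, the two monotonicity properties of $\mu$ give
\[
\int_0^1\frac{\mu(y)}{y\,(y+\e)}\d y\le\frac1\e\int_0^\e\frac{\mu(y)}y\d y+\int_\e^1\frac{\mu(y)}{y^2}\d y\le\Big(2+\log\frac1\e\Big)\frac{\mu(\e)}\e .
\]
Lemma~\ref{lem:key} thus implies
\begin{equation}\label{eq:M2}
\int_0^tM^2\d t'\le C\big(1+\tau(t)\big)\,\sigma\big(5\tau(t)\big),\qquad t<T^* .
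\end{equation}

The function $\tau$ is continuous and strictly increasing. Suppose that $\tau(t')=\lambda\ge1$ and $\tau(t'')=2\lambda$. By the Cauchy--Schwarz inequality and \eqref{eq:M2},
\[
\lambda^2=\Big(\int_{t'}^{t''}M\d t\Big)^2\le C(t''-t')\,\lambda\,\sigma(10\lambda).
\]
Since $\sigma$ is nondecreasing, we deduce that
\begin{equation}\label{eq:doubling}
t''-t'\ge\frac{c\lambda}{\sigma(10\lambda)}\ge c\int_{10\lambda}^{20\lambda}\frac{\mathrm ds}{\sigma(s)} .
\end{equation}

If $2^n\le\tau(t)<2^{n+1}$ with $n\ge1$, we sum \eqref{eq:doubling} over $\lambda=1,2,\dots,2^{n-1}$. This yields
\[
t\ge c\big(\Os(10\cdot2^n)-\Os(10)\big)\ge c\big(\Os(\tau(t))-\Os(10)\big).
\]
Thus \eqref{eq:upper-clock} holds when $\tau(t)\ge2$. It is trivial otherwise.

Suppose that $T^*<\infty$. By Lemma~\ref{lem:max}, $\tau(t)\to\infty$. Then \eqref{eq:upper-clock} gives $\Os(\infty)<\infty$, so $\mu$ is not Osgood. Finally, summing \eqref{eq:doubling} over $\lambda=2^k\tau(t)$, $k\ge0$, gives \eqref{eq:terminal}. \qed

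\section{The threshold and the endpoint space}\label{sec:threshold}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
(i) If $\mu$ is Osgood, apply Theorem~\ref{thm:global}. Otherwise let $\nu=\min(\mu,\mu_2)$. This modulus is admissible, and it is not Osgood because $1/\nu\le1/\mu+1/\mu_2$. Extend it by $\nu(0)=0$, and set
\[
\omega_0(x)=-\sgn(\sin x)\,\nu(|\sin x|).
\]
The function $\nu$ is locally Lipschitz on $(0,1]$, with $0\le\nu'\le\nu/r\le\mu_2/r\in L^2(0,1)$. Hence $\omega_0\in X^1$. It has exactly two zeros. Since $\nu$ is increasing and subadditive, $\omega_0$ has modulus of continuity $2\nu\le2\mu$. Finally, $\int_\T\d x/|\omega_0|<\infty$, so $T^*<\infty$ by Theorem~\ref{thm:blowup}(i).

(ii) The upper bound on $|\omega_0|$ extends to $|y|\le1$ after enlarging the constant. The claim follows from Theorem~\ref{thm:blowup}(ii) and Theorem~\ref{thm:global}.

(iii) Here $\sigma(s)=(2q+1+s)^q$. For large $\lambda$, the quantity $\Os(\lambda)$ is comparable to $\lambda^{1-q}$ if $q<1$, and to $\log\lambda$ if $q=1$. The bounds for $q\le1$ now follow from \eqref{eq:upper-clock} and \eqref{eq:lower-clock}.

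If $q>1$, then $T^*<\infty$ by (ii), and \eqref{eq:terminal} gives
\[
\tau(t)\ge c\,(T^*-t)^{-1/(q-1)}\qquad\text{for $t$ near }T^* .
\]
Since $\dot\tau=M$, this rules out $M(t)=o\big((T^*-t)^{-q/(q-1)}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
(i) For $0<|y|\le1$, the Cauchy--Schwarz inequality gives
\[
|\omega_0(x_0+y)|\le\sum_k|\widehat\omega_0(k)|\min(2,|ky|)\le C\|\omega_0\|_{H^{3/2}}\,\mu_{1/2}(|y|).
\]
Since $\mu_{1/2}$ is Osgood, Theorem~\ref{thm:global} applies.

(ii) For $N\in\mathbb N$, let $B_N$ be the set of data in $X^s$ with $\sup_{t<T^*}\|H\omega(t)\|_{L^\infty}\le N$. We first show that $B_N$ is closed. Let $\omega_0^n\in B_N$ converge to $\omega_0$. By \eqref{eq:Cauchy} and \eqref{eq:H1}, the solutions $\omega^n$ are global and bounded in $H^1$ on compact time intervals, uniformly in $n$. Subtracting the equations gives, for $t<T^*(\omega_0)$,
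\[
\frac{\mathrm d}{\mathrm dt}\|\omega^n-\omega\|_{L^2}^2\le C\big(\|\omega^n\|_{H^1}+\|\omega\|_{H^1}\big)\|\omega^n-\omega\|_{L^2}^2 .
\]
Hence $\omega^n(t)\to\omega(t)$ in $L^2$. By interpolation, $H\omega^n(t)\to H\omega(t)$ uniformly. Thus $\omega_0\in B_N$, and the complement of $\bigcup_NB_N$ is a $G_\delta$ set. The same bounds show that this complement contains all data with $T^*<\infty$.

We turn to density. Let $P_0$ be a mean-zero trigonometric polynomial. By Sard's theorem, $P_0+\alpha\cos x+\beta\sin x$ has only simple zeros for almost every $(\alpha,\beta)$. It therefore suffices to approximate a mean-zero trigonometric polynomial $P$ whose zeros $x_1,\dots,x_n$ are simple. Choose a smooth function $\chi$, supported away from these zeros, with $\int_\T\chi=1$. Set
\[
R=P\sum_{j=1}^n\ell_q(\cdot-x_j),\qquad \omega_0=P+\delta\Big(R-\chi\int_\T R\d x\Big).
\]
For small $\delta>0$, the function $\omega_0$ has the same zeros as $P$, and $|\omega_0(x_j+y)|\ge c\mu_q(|y|)$ for small $y\neq0$.

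Take $q=\frac14$. By Lemma~\ref{lem:logs}, $\omega_0\to P$ in $X^{3/2}$ as $\delta\to0$. By \eqref{eq:lower-clock}, either $T^*<\infty$ or $\Gamma(t)\ge ct^{4/3}$ for large $t$. In both cases $\|H\omega\|_{L^\infty}$ is unbounded.

Now take $q=2$. Then $\omega_0\to P$ in $X^s$ for every $s<\frac32$, and $T^*<\infty$ by Theorem~\ref{thm:blowup}(ii).

(iii) The datum has exactly two zeros. The zero at the origin is active, and $|\omega_0|$ is comparable to $\mu_q$ near it. The zero at $\pi$ is compressed. The regularity of $\omega_0$ follows from Lemma~\ref{lem:logs}, and the remaining assertions follow from Theorem~\ref{thm:threshold}. For $q<\frac12$, we use that $\Gamma(t)\ge ct^{1/(1-q)}$ rules out $\|H\omega(t)\|_{L^\infty}=o(t^{q/(1-q)})$.
\end{proof}

\end{document}
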